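\documentclass[a4paper, 11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{rmk}{Remark}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Regularity of stable minimal hypersurfaces with triple junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a stationary integral $n$-varifold in $\R^{n+1}$ which bounds a partition, is stable under ambient deformations, and whose singularities are triple junctions outside a set of $\sigma$-finite $\cH^{n-2}$ measure. We show, in every dimension, that if $V$ is close to a hyperplane of any multiplicity, then $V$ is a sum of smooth minimal graphs. This extends the sheeting theorem of Schoen and Simon to soap films. Consequently, limits of such varifolds have no branch points, and the $\cH^{n-1}$ measure of their singular sets is bounded in terms of area alone. For equal surface tensions we also show that the half-hyperplanes of any classical tangent cone to a limit meet at multiples of $60^\circ$.
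\end{abstract}

\section{Introduction}

Let $n\geq2$ and let $V$ be a stationary integral $n$-varifold in an open set $U\subseteq\R^{n+1}$; we use the notation of~\cite{GMT}. A point is a \emph{triple junction} of $V$ if near that point
\begin{equation}\label{form}
V=\sum_{k=1}^3\theta_k|M_k|,
\end{equation}
where the $\theta_k$ are positive integers and the $M_k$ are embedded $C^{1,\beta}$ hypersurfaces-with-boundary which meet only along a common boundary $\Gamma$ containing the point. Stationarity means that the $M_k$ are minimal and that their outward conormals $\eta_k$ satisfy
\begin{equation}\label{balance}
\theta_1\eta_1+\theta_2\eta_2+\theta_3\eta_3=0\quad\text{on }\Gamma.
\end{equation}
By the Hopf lemma and (\ref{balance}) the sheets are pairwise transverse, and by~\cite{KNS,Kru} they are smooth up to $\Gamma$.

Write $\nu$ for a unit normal to $V$ and $A$ for the second fundamental form of $\op{reg}V$. The second variation of area along a compactly supported vector field $\zeta$ with Jacobian matrix $M=(D_j\zeta_i)$ is, by~\cite[Section 9]{GMT},
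\begin{equation}\label{second}
\begin{split}
\delta^2V(\zeta)=\int\big(&(\op{tr}M)^2-\op{tr}M^2+|M^T\nu|^2-2(\op{tr}M)\,\nu\cdot M\nu\\
&+2\,\nu\cdot M^2\nu-(\nu\cdot M\nu)^2\big)\,d\|V\|.
\end{split}
\end{equation}
We let $\cS(U)$ be the class of stationary integral $n$-varifolds $V$ in $U$ with the following properties.
\begin{enumerate}
\item[(S1)] The closed set $\Sigma$ of singular points which are not triple junctions has $\sigma$-finite $\cH^{n-2}$ measure.
\item[(S2)] $V$ bounds a partition: there is a locally constant map $\mathbf c$ from $U\setminus\op{spt}\|V\|$ to a Hilbert space such that, at each regular point, the distance $|\mathbf c^+-\mathbf c^-|$ between its values on the two sides is the multiplicity of $V$.
\item[(S3)] $V$ is stable: $\delta^2V(\zeta)\geq0$ for all $\zeta\in C_c^\infty(U\setminus\Sigma;\R^{n+1})$.
\end{enumerate}
Our main result says that such a varifold has no singularities at all when it is weakly close to a hyperplane.

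\begin{thm}\label{mainthm}
For each $n\geq2$ and $\Lambda>0$ there are $\eps,C>0$ with the following property. If $V\in\cS(B_2)$, $\|V\|(B_2)\leq\Lambda$ and
\[
E^2=\int_{B_2}x_{n+1}^2\,d\|V\|\leq\eps,
\]
then in $B^n_{1/4}\times(-\frac12,\frac12)$ we have $V=\sum_{k=1}^Q|\op{graph}u_k|$ for some integer $Q\geq0$ and smooth solutions $u_1\leq\dots\leq u_Q$ of the minimal surface equation with $\|u_k\|_{C^2}\leq CE$.
\end{thm}

\begin{rmk}
Condition (S2) plays the role of two-sidedness. For multiplicity one it says only that the two sides of each face lie in different components of the complement: assign to the components orthogonal vectors of length $1/\sqrt2$. It also holds for the interface between three immiscible fluids with integer surface tensions satisfying the triangle inequality. Condition (S1) allows tetrahedral singularities. No bound is assumed on the number of chambers or on the size of the junction set.
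\end{rmk}

\begin{rmk}
Stability of $\op{reg}V$ cannot replace (S3). Two catenoidal graphs and a disc meeting at $120^\circ$ along a circle satisfy (S1) and (S2), have stable regular part, and blow down to a plane of multiplicity two (see~\cite{BKMW}). Nor can one allow four sheets in (\ref{form}), as two hyperplanes crossing at a small angle show.
\end{rmk}

Applying Theorem \ref{mainthm} at large scales gives a Bernstein theorem.

\begin{cor}
If $V\in\cS(\R^{n+1})$ has a tangent cone at infinity supported in a hyperplane, then $V$ is a finite sum of parallel hyperplanes.
\end{cor}

Without junctions, Theorem \ref{mainthm} goes back to Schoen and Simon~\cite{SS}. Wickramasekera~\cite{Wic} replaced their hypothesis on the size of the singular set by the absence of junctions, and Krummel~\cite{Kru} showed that it suffices to exclude smooth junctions. Later work treats immersed and branched hypersurfaces~\cite{Bel,MX,WZ2}, and capillary and free boundary problems~\cite{WZ1,BLPS}. Near a hyperplane of multiplicity $Q$, the theory of Minter and Wickramasekera~\cite{MW} assumes that there is no junction of density less than $Q$. The multiplicity two theorem of~\cite{BKMW} likewise has a hypothesis that excludes triple junctions in flat regions of density less than two. Here their absence is the conclusion. Triple junctions are well understood for minimizers and near multiplicity one cones~\cite{Tay,Sim,CES}, and for stable surfaces with $n=2$ there are curvature estimates and Bernstein theorems of G.~Wang~\cite{Wan1,Wan2}.

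The proofs in~\cite{SS,Bel} insert the tilt of the tangent plane into the stability inequality. This is not an admissible variation at a junction, and we use stability in two other ways. Variations which are constant on faces give a Hardy inequality for $|A|^2$. With it we show that the tilt excess decays unless a fixed fraction of it comes from regions of large tilt. Horizontal dilations then show that such regions cannot concentrate on sets of dimension less than $n-1$. The bound on $\int|A|^2$ forces them to be at most $(n-2)$-dimensional, and a selection of scales turns this into a contradiction.

Variations constant on faces are familiar in the theory of clusters~\cite{HMRR,MN,Wan1}. Instability under dilation is Derrick's argument~\cite{Der}, and stability was used to exclude concentration for harmonic maps in~\cite{LW}. We localize it with the tangent spaces to a measure of~\cite{BBS}. Lemma \ref{tilt} is an approximate form of Maxwell's description of a balanced polyhedral complex by a convex function.

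Theorem \ref{mainthm} leads to a description of weak limits. For an arbitrary stationary integral varifold, the singular set has dimension at most $n-1$ by the recent preprint~\cite{OAI}; in the present setting much more holds.

\begin{thm}\label{thm2}
Let $V_j\in\cS(B_2)$, $\|V_j\|(B_2)\leq\Lambda$, and $V_j\to V$ as varifolds.
\begin{enumerate}
\item[(i)] Every point at which $V$ has a tangent cone supported in a hyperplane is regular, and the convergence is smooth, with multiplicity, near $\op{reg}V$.
\item[(ii)] $\op{sing}V$ is countably $(n-1)$-rectifiable and $\cH^{n-1}(\op{sing}V\cap B_1)\leq C(n,\Lambda)$.
\item[(iii)] Suppose the $V_j$ have multiplicity one. If a tangent cone to $V$ is a sum of half-hyperplanes with a common boundary, then all angles between them are multiples of $\pi/3$.
\end{enumerate}
\end{thm}

We work only in Euclidean space, and we do not know whether (S2) can be omitted.

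\section{Proof of Theorem \ref{mainthm}}

We begin with the three inequalities on which the proof rests.

\begin{lemma}\label{ineq}
Let $V\in\cS(U)$. Then $\delta^2V(\zeta)\geq0$ for all $\zeta\in C_c^\infty(U;\R^{n+1})$. For all $\varphi\in C_c^\infty(U)$,
\begin{equation}\label{hardy}
\int|A|^2\varphi^2\,d\|V\|\leq\int|\nabla\varphi|^2\,d\|V\|,
\end{equation}
and for all unit vectors $e,e',e''$ with $e'\perp e''$,
\begin{equation}\label{curl}
\left|\int(e\cdot\nu)\big((e'\cdot\nu)D_{e''}\varphi-(e''\cdot\nu)D_{e'}\varphi\big)\,d\|V\|\right|\leq\int|A||\varphi|\,d\|V\|.
\end{equation}
\end{lemma}

\begin{proof}
Compact subsets of $\Sigma$ have zero capacity. Indeed, cover a piece of finite $\cH^{n-2}$ measure by small balls with $\sum r_i^{n-2}\leq C$ and take the supremum of the usual cutoff functions. By the monotonicity formula the supremum of their gradients is bounded in $L^2(\|V\|)$. It tends weakly to zero with the radii, so convex combinations make it small in norm. Summing over the pieces and using compactness gives cutoffs equal to $1$ near the compact set and arbitrarily small in $W^{1,2}(\|V\|)$. It therefore suffices to treat test functions supported away from $\Sigma$. In particular the first assertion holds.

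Along a junction $\Gamma$, let $\nu_k$ be the rotation of $\eta_k$ by $\pi/2$ in the normal plane of $\Gamma$. Then $\sum\theta_k\nu_k=0$, and $\eta_k\wedge\nu_k$ is independent of $k$. The field $W=(e'\cdot\nu)e''-(e''\cdot\nu)e'$ is tangent to each sheet, is divergence free because $A$ is symmetric, and has $|W|\leq1$. Apply the divergence theorem to $\varphi(e\cdot\nu)W$. The boundary terms cancel because $W\cdot\eta_k$ is independent of $k$, and (\ref{curl}) follows.

For (\ref{hardy}), note that (S3) extends to continuous fields which are smooth on each closed sheet. To approximate such a field, interpolate it in a thin tube about $\Gamma$ with its value at the nearest point of $\Gamma$. On a sheet write $\zeta=T+f\nu$ with $T$ tangential, and let $A\tau=D_\tau\nu$. The integrand of (\ref{second}) is
\[
|\nabla f-AT|^2+(\op{div}T)^2-\op{tr}(\nabla T+fA)^2=|\nabla f|^2-|A|^2f^2+\op{div}Z,
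\]
by the Gauss and Codazzi equations, where $Z=(\op{div}T)T-\nabla_TT-2fAT$. If $T=a\eta$ on $\Gamma$ and $H$ is the mean curvature vector of $\Gamma$, then $\op{div}_\Gamma\eta=-H\cdot\eta$ and $\eta\cdot A\eta=H\cdot\nu$. Hence
\[
Z\cdot\eta=-a^2H\cdot\eta-2af\,H\cdot\nu.
\]

Let $\mathbf n=(\mathbf c^+-\mathbf c^-)/|\mathbf c^+-\mathbf c^-|$, where $\mathbf c^+$ is the value on the side to which $\nu$ points. This is a locally constant unit vector. On $\op{spt}\varphi$ it takes values in a finite dimensional space, with orthonormal basis $\{\mathbf e_l\}$. At a junction both $\theta_k\mathbf n_k$ and $\theta_k\nu_k$ are the sides of a triangle with side lengths $\theta_k$. So there is a linear isometry $L$ defined on the normal plane of $\Gamma$ with $L\nu_k=\mathbf n_k$ for all $k$.

Take $\zeta_l$ with normal part $f_l=\varphi\,\mathbf n\cdot\mathbf e_l$, and choose its tangential part on each sheet so that $\zeta_l=\varphi L^*\mathbf e_l$ on $\Gamma$. Then $\sum f_l^2=\varphi^2$ and $\sum|\nabla f_l|^2=|\nabla\varphi|^2$, while on $\Gamma$ we have $\sum a_l^2=\varphi^2$ and $\sum a_lf_l=0$. The boundary integrand in $\sum_l\delta^2V(\zeta_l)$ is thus $-\varphi^2H\cdot\sum\theta_k\eta_k=0$. This proves (\ref{hardy}).
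\end{proof}

Write points as $X=(x,y)\in\R^n\times\R$, and let $\pi(X)=x$. Let $D_r(x)$ be the \emph{closed} disc in $\R^n$ and $C_r(x)=D_r(x)\times\R$; the center is omitted when it is $0$. Lebesgue measure is denoted by $|\cdot|$. Put
\[
\nu=(\nu',\nu_y),\qquad s=|\nu'|^2,\qquad\sigma=\pi_\#(s\|V\|),\qquad\alpha=\pi_\#(|A|^2\|V\|).
\]
The next lemma shows that tilt cannot appear at a small scale without curvature at an intermediate scale, however many junctions there are.

\begin{lemma}\label{tilt}
Let $V\in\cS(\op{int}C_R)$ have bounded support. If $0<r\leq R/40$ and $\|V\|(C_{2r})\leq Kr^n$, then
\[
r^{-n}\sigma(D_r)\leq C(n)K\left(R^{-n}\int\sqrt s\,d\|V\|+\int\frac{|A|}{(r+|x|)^{n-1}}\,d\|V\|\right).
\]
\end{lemma}

\begin{proof}
Take $R=1$ and call the expression in parentheses $I$. Given $y_0$, choose a smooth nonincreasing $\psi:\R\to[0,1]$ with $|\psi'|\geq1/(4r)$ on $[y_0-r,y_0+r]$. Set
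\[
P=\pi_\#(\psi(y)\nu_y\nu'\|V\|),\qquad a=\pi_\#(|A|\,\|V\|).
\]
Use (\ref{curl}) with $e=e''$ horizontal, $e'$ vertical, and $\varphi$ the product of $\psi$ with a nonnegative function of $x$. This gives, in the sense of distributions,
\begin{equation}\label{monotone}
D_e(e\cdot P)\geq\pi_\#\big(|\psi'|(e\cdot\nu)^2\|V\|\big)-a.
\end{equation}
Let $P_r$ and $a_r$ be mollifications at scale $r$. For $x\in D_{2r}$ and $\frac14\leq t\leq\frac12$,
\[
e\cdot P_r(x)\leq|P_r(x+te)|+\int_0^ta_r(x+t'e)\,dt'.
\]
Taking the positive part and averaging over $e$ and $t$, we get $|P_r|\leq CI$ on $D_{2r}$. Now sum the mollified inequality (\ref{monotone}) over a basis of $\R^n$ and integrate over $D_{2r}$:
\[
\frac1{4r}\int_{D_r\times[y_0-r,y_0+r]}s\,d\|V\|\leq Cr^{n-1}I+a(D_{3r})\leq Cr^{n-1}I.
\]
By the monotonicity formula, $CK$ such boxes cover $\op{spt}\|V\|\cap C_r$.
\end{proof}

Let $\cS_\Lambda$ be the set of $V\in\cS(\op{int}C_9)$ with bounded support and mass at most $\Lambda$. Let $\overline\cS_\Lambda$ be the set of limits of sequences in $\cS_\Lambda$ with uniformly bounded supports. For such a limit, $\alpha$ denotes a weak limit of the measures $\alpha$ of the sequence. Limits are stationary and integral and satisfy $\delta^2V\geq0$. By (\ref{hardy}),
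\begin{equation}\label{alphabound}
\alpha(D_r(x))\leq Cr^{-2}\|V\|(C_{2r}(x)).
\end{equation}
Unless stated otherwise, constants now depend only on $n$ and $\Lambda$.

We use Almgren's Lipschitz approximation theorem~\cite[Chapter 3]{Alm}, see also~\cite{BDD}, in the following form. For all sufficiently small $\delta>0$, depending on $n$ and $\Lambda$, let $V$ be a stationary integral varifold in $\op{int}C_9$ with bounded support, mass at most $\Lambda$, and $\sigma(D_8)\leq\delta$. Then there are functions $u_1\leq\dots\leq u_Q$ on $D_4$, with Lipschitz constant at most $1$ and $|u_k|\leq\sup_{\op{spt}\|V\|\cap C_8}|y|$, such that $V=\sum|\op{graph}u_k|$ over
\[
G=\{x\in D_4:\sigma(D_r(x))<\delta r^n\text{ for all }r\in(0,1]\}.
\]
Moreover, for $x\in D_4$,
\begin{equation}\label{mass}
\|V\|(C_r(x))\leq Cr^n\quad\text{if }\sigma(D_t(x))\leq\delta t^n\text{ for all }t\in[r,1].
\end{equation}
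The description of $G$ and (\ref{mass}) come from the standard proof: in a cylinder with small tilt, $V$ is close to a sum of horizontal planes, whose integer multiplicities are preserved as the cylinder shrinks. When $\sigma(D_8)$ is small, Vitali's covering lemma and (\ref{mass}) give
\begin{equation}\label{massexcess}
\big|\pi_\#\|V\|-Q\,dx\big|(D_3)\leq C\sigma(D_8).
\end{equation}

The mass bound leaves only finitely many triple junction cones up to rotation. We fix $\delta$ so small that every point of $\op{spt}\|V\|\setminus\Sigma$ over $G$ is regular with slope less than $1$. Let $\delta_1\leq40^{-n}\delta$ be a constant to be fixed in the next proof. For $x\in D_3$ and $\tau\in(0,1]$ define
\begin{gather*}
R(x)=\max\{r\in[0,1]:\sigma(D_r(x))\geq\delta_1r^n\},\qquad U_\tau=\bigcup_{R(x)\geq\tau}D_{R(x)}(x),\\
m(\tau)=\tau^2\alpha(D_4)+|U_\tau|.
\end{gather*}
When $\sigma(D_8)$ is small, $R(x)$ is small, equality holds at $r=R(x)$ if $R(x)>0$, and (\ref{mass}) applies for $r\geq R(x)$. The quantity $m(\tau)$ controls how far each individual $u_k$ is from solving the minimal surface equation. Let $F(p)=p/\sqrt{1+|p|^2}$.

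\begin{lemma}\label{approx}
Let $V\in\cS_\Lambda$ with $\sigma(D_8)$ sufficiently small, and let $m=m(\tau)$ for any $\tau\in(0,1]$. Then
\begin{equation}\label{bad}
|D_3\setminus G|+\|V\|(\pi^{-1}(D_3\setminus G))\leq Cm.
\end{equation}
For each $k$ and each $\varphi$ supported in $D_2$ with Lipschitz constant at most $1$,
\begin{equation}\label{flux}
\left|\int F(Du_k)\cdot D\varphi\,dx\right|\leq Cm+C\sqrt m\,\|D\varphi\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
For $x\in D_3\setminus G$ let $r(x)$ be the largest $r\leq1$ with $\sigma(D_r(x))\geq\delta r^n$. Then $r(x)\leq R(x)/40$. Lemma \ref{tilt}, (\ref{mass}) and the Cauchy--Schwarz inequality give
\[
\delta\leq C\sqrt{\delta_1}+C\sum_t\big(t^{2-n}\alpha(D_t(x))\big)^{1/2},
\]
where $t$ runs over the radii $2^{-l}R(x)\geq r(x)$, $l\geq0$. Fix $\delta_1$ so that the first term is at most $\delta/2$. Since $\sum(t/R(x))^{1/2}\leq C$, one of these radii satisfies
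\begin{equation}\label{curved}
t^{n-1}\leq CR(x)\,\alpha(D_t(x)).
\end{equation}
Choose disjoint discs $D_{t_i}(x_i)$ of this kind such that the interiors of the $D_{5t_i}(x_i)$ cover $D_3\setminus G$. Put $R_i=R(x_i)$. We claim that
\begin{equation}\label{packing}
\sum_it_i^n\leq C\sum_iR_i^2\alpha(D_{t_i}(x_i))\leq Cm.
\end{equation}
The first inequality follows from (\ref{curved}). In the second sum, the terms with $R_i<\tau$ contribute at most $\tau^2\alpha(D_4)$. From the remaining discs $D_{R_i}(x_i)$ select a disjoint subfamily, indexed by $j$, such that each $D_{R_i}(x_i)$ lies in some $D_{5R_j}(x_j)$. By (\ref{alphabound}) and (\ref{mass}) the remaining terms contribute at most
\[
C\sum_jR_j^2\alpha(D_{5R_j}(x_j))\leq C\sum_jR_j^n\leq C|U_\tau|.
\]
This proves (\ref{packing}), and (\ref{bad}) follows from (\ref{mass}).

By mollification it suffices to prove (\ref{flux}) for smooth $\varphi$ supported in $\op{int}D_3$. Let $G'$ be the open set of points over which $V$ is regular with slope less than $1$. It contains $G\setminus\pi(\Sigma)$. Over $G'$ order the sheets by height, with multiplicity. Let $Z$ be $F$ of the gradient of the $k$-th sheet, or $0$ where there are fewer than $k$ sheets. Then $Z$ is smooth, bounded and divergence free on $G'$, and $Z=F(Du_k)$ a.e.\ on $G$.

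The compact set $\op{spt}\varphi\setminus G'$ is covered by the interiors of the $D_{5t_i}(x_i)$ and by $\pi(\Sigma)$, and $\cH^{n-1}(\pi(\Sigma))=0$. Cutting $\varphi$ off around these sets and testing $\op{div}Z=0$, we obtain
\[
\left|\int F(Du_k)\cdot D\varphi\right|\leq C\sum_it_i^n+C\sum_it_i^{n-1}\inf_{D_{t_i}(x_i)}|\varphi|.
\]
By (\ref{curved}) and (\ref{packing}) the last sum is at most $C\sqrt m\,(\int\varphi^2d\alpha)^{1/2}$. By (\ref{hardy}) and (\ref{bad}), $\int\varphi^2d\alpha\leq C\|D\varphi\|_{L^2}^2+Cm$. This proves (\ref{flux}).
\end{proof}

Let $b(r)$ be the infimum, over linear functions $\ell$ of $x$, of $\sup|y-\ell(x)|$ on $\op{spt}\|V\|\cap C_r$.

\begin{lemma}\label{decay}
There is $C_0=C_0(n,\Lambda)$ such that for all $0<\theta'\leq\theta\leq1/10$ there is $\eta>0$ with the following property. Let $V\in\overline\cS_\Lambda$ and $0<h\leq\eta$. Suppose $\sigma(D_8)\leq h^2$ and $m(\tau)\leq\eta h^2$ for some $\tau$. Then:
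\begin{enumerate}
\item[(a)] $\sigma(D_\theta)\leq C_0\theta^nh^2$;
\item[(b)] if also $|y|\leq h$ on $\op{spt}\|V\|\cap C_8$, then $b(\theta)\leq C_0\theta^2h+C_0b(\theta')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Supports of stationary integral varifolds converge locally in Hausdorff distance, and our discs are closed. Hence $\sigma(D_8)$, $m(\tau)$, $b(\theta')$ and the height in $C_8$ are upper semicontinuous. It is therefore enough to prove the lemma for $V\in\cS_\Lambda$, with $2\theta$ in place of $\theta$ on the left sides.

Consider a sequence of such varifolds with $\eta\to0$. Let $c_k$ be the mean of $u_k$ on $D_2$ in case (a), and $c_k=0$ in case (b). By (\ref{bad}), $\int_{D_2}|Du_k|^2\leq Ch^2$. Along a subsequence, $Q$ is constant and $(u_k-c_k)/h\to v_k$ weakly in $W^{1,2}(D_2)$ and strongly in $L^2$. Use (\ref{flux}) with $\varphi$ equal to $h$ times a fixed test function. Since $|F(p)-p|\leq|p|^2$, we find that $v_k$ is harmonic.

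Next use a fixed multiple of $\varphi=\chi^2(u_k-c_k-hv_k)$, where $\chi$ is a cutoff function. Together with the convergence just stated, this gives
\[
\int\chi^2\big(F(Du_k)-F(hDv_k)\big)\cdot(Du_k-hDv_k)=o(h^2).
\]
So $Du_k/h\to Dv_k$ strongly in $L^2(D_1)$. By (\ref{bad}),
\[
\limsup h^{-2}\sigma(D_{2\theta})\leq\sum_k\int_{D_{2\theta}}|Dv_k|^2\leq C\theta^n,
\]
which proves (a).

In case (b) we may assume $Q\geq1$ and $b(\theta')/h\to\beta$. We have $|v_k|\leq1$, and the mean value property on $D_{\theta'}$ gives $|v_k(0)|\leq\beta$. Since $v_k-v_1\geq0$, Harnack's inequality gives $v_k-v_1\leq C\beta$ on $D_1$. Thus $|v_k-\ell|\leq C(\theta^2+\beta)$ on $D_{4\theta}$ for all $k$, where $\ell(x)=Dv_1(0)\cdot x$. The function $|y-h\ell(x)|$ is subharmonic on $V$. The mean value inequality and (\ref{bad}) now give $\limsup b(2\theta)/h\leq C(\theta^2+\beta)$, which proves (b).
\end{proof}

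We turn to the second use of stability. From now on
\[
d=n-\tfrac32.
\]
The measure $q$ in the next lemma records the part of the tilt excess that comes from regions of large tilt.

\begin{lemma}\label{derrick}
Let $V_j\in\overline\cS_\Lambda$, $\eps_j\to0$ and $\sigma_j(D_8)=O(\eps_j^2)$. Suppose that on $\op{int}D_3$
\[
\eps_j^{-2}\sigma_j\to\sigma_\infty,\qquad\eps_j^{-2}\pi_\#(s^2\|V_j\|)\to q.
\]
Then $\sigma_\infty(D_r(x))=O(r^d)$ as $r\to0$ for $q$-a.e.\ $x$.
\end{lemma}

\begin{proof}
By (\ref{massexcess}) we may pass to a subsequence along which, for every $n\times n$ matrix $M$,
\begin{gather*}
\eps_j^{-2}(\pi_\#\|V_j\|-Q_j\,dx)\to\rho\,\mu,\qquad\eps_j^{-2}\pi_\#(\nu'\otimes\nu'\,\|V_j\|)\to\mathbf E\,\mu,\\
\eps_j^{-2}\pi_\#\big((\nu'\cdot M\nu')^2\|V_j\|\big)\to\mathbf Q(M)\,\mu.
\end{gather*}
Here $\mu\geq\sigma_\infty$ is a finite measure, and the densities $\rho$, $\mathbf E$, $\mathbf Q$ are bounded. At $\mu$-a.e.\ point, $\mathbf E$ is a nonnegative symmetric matrix, $\mathbf Q$ is a nonnegative quadratic form, and $\mathbf Q(\Pi)\leq\Pi:\mathbf E$ for every orthogonal projection $\Pi$. Also $q=\mathbf Q(I)\mu$.

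Let $M=D\zeta$ with $\zeta\in C_c^\infty(\op{int}D_3;\R^n)$, and regard $\zeta$ as a horizontal field independent of $y$. Both $\op{tr}M$ and $(\op{tr}M)^2-\op{tr}M^2$ have integral zero with respect to $dx$. Hence stationarity and (\ref{second}) give in the limit
\begin{gather}
\int(\rho\op{tr}M-M:\mathbf E)\,d\mu=0,\label{lim1}\\
\int\Big(\rho\big((\op{tr}M)^2-\op{tr}M^2\big)+\big(MM^T-2(\op{tr}M)M+2M^2\big):\mathbf E-\mathbf Q(M)\Big)d\mu\geq0.\label{lim2}
\end{gather}
These persist for $M$ in the $L^2(\mu)$ closure of such gradients.

Consider the fields $v\in L^2(\mu;\R^n)$ for which $\op{div}(v\mu)=w\mu$ with $w\in L^2(\mu)$. Choose a countable dense set of them and let $T(x)$ be the span of their values at $x$. Suppose $f\in L^2(\mu;\R^n)$ and $f(x)\perp T(x)$ a.e. Then $(0,f)$ is orthogonal to all such pairs $(w,v)$, so it lies in the $L^2(\mu)$ closure of $\{(g,Dg):g\in C_c^\infty\}$. Consequently, in (\ref{lim1}) and (\ref{lim2}) we may add to $M$ any bounded measurable matrix field whose rows are orthogonal to $T(x)$.

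Let $\Pi(x)$ be the projection onto $T(x)^\perp$ and $k(x)$ its rank. From (\ref{lim1}) we get $\mathbf E\Pi=\rho\Pi$ a.e. In particular $\rho\geq0$ where $k\geq1$. Let $B\subseteq\{k\geq2\}$ be a Borel set with compact closure in $\op{int}D_3$. Taking $M=1_B\Pi$ in (\ref{lim2}) gives
\[
\int_B\big(k(2-k)\rho-\mathbf Q(\Pi)\big)\,d\mu\geq0.
\]
So $(k-2)\rho=0$ and $\mathbf Q(\Pi)=0$ a.e.\ on $B$. Next take $M=D\zeta+t1_B\Pi$ with $\zeta(x)=x$ near $\overline B$. The left side of (\ref{lim2}) is now affine in $t$, with slope
\[
\int_B(4k\rho-2k\op{tr}\mathbf E)\,d\mu=-2\int_Bk\,(I-\Pi):\mathbf E\,d\mu.
\]
The slope must vanish. Thus $\mathbf Q(I)=\mathbf Q(I-\Pi)\leq(I-\Pi):\mathbf E=0$ a.e.\ on $B$. We conclude that $\dim T(x)\geq n-1$ for $q$-a.e.\ $x$.

Fix such an $x$ which is a $\mu$-Lebesgue point of all the chosen $v$ and $w$. As $r\to0$, any weak limit of $\mu(x+r\,\cdot)/\mu(D_r(x))$ on $\op{int}D_1$ has mass at most $1$ and vanishing derivatives in the directions of $T(x)$. It therefore gives $D_\theta$ mass at most $C\theta^{n-1}$. For a small fixed $\theta$ and all small $r$, it follows that $\mu(D_{\theta r}(x))\leq\theta^d\mu(D_r(x))$. Iterating proves the lemma.
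\end{proof}

Call $W$ an \emph{entire limit} if it is a limit of varifolds in $\cS(B_{R_j})$ with $R_j\to\infty$, and $\|W\|(B_R)\leq\Lambda R^n$ for some $\Lambda$ and all $R$. We always pass to a subsequence along which the measures $|A|^2\|V_j\|$ converge.

\begin{lemma}\label{liouville}
Let $W$ be an entire limit with $|y|\leq K(1+|x|^{1/8})$ on its support for some $K$. Then $s=0$ $\|W\|$-a.e.
\end{lemma}

\begin{proof}
Suppose $\sigma\neq0$. Caccioppoli's inequality~\cite[Section 22]{GMT} gives $\sigma(D_R)=O(R^{n-7/4})=o(R^d)$. For a disc $D=D_r(x)$ put $\eps(D)^2=r^{-n}\sigma(D)$. For a small $\eps_0$, let $\mathcal D$ be the family of discs with
\begin{equation}\label{outer}
0<\eps(D)\leq\eps_0,\qquad\sigma(D_{tr}(x))\leq t^d\sigma(D)\quad\text{for all }t\geq1.
\end{equation}
Maximizing $R^{-d}\sigma(D_R)$ over $R\geq R_1$, with $R_1$ large, shows that $\mathcal D$ contains discs with $\eps(D)$ arbitrarily small.

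Apply (\ref{mass}) starting from a large scale. It shows that the mass ratios of the cylinders over discs in $\mathcal D$, and over all larger concentric discs, are uniformly bounded. After increasing $\Lambda$, the corresponding rescalings of $W$ belong to $\overline\cS_\Lambda$. Fix $\theta\leq1/10$ with $8^dC_0\theta^{3/2}<1$, and put
\[
\Psi(D)=r^{2-n}\alpha(D_{4r/\theta}(x)).
\]
By (\ref{alphabound}), $\Psi\leq C$ on $\mathcal D$.

Given $D\in\mathcal D$, translate and rescale so that $D=D_\theta$, and write $\eps=\eps(D)$. Then $\sigma(D_8)\leq h^2$, where $h^2=8^d\theta^{3/2}\eps^2$, and the conclusion of Lemma \ref{decay}(a) is false. If $\eps_0$ is small, we deduce that $m(\tau)\geq c\eps^2$ for every $\tau$. First take $\tau=1$, for which $U_\tau$ is empty. Then take $\tau=c'\eps$ with $c'$ small. This yields
\begin{equation}\label{lower}
\Psi(D)\geq c\,\eps^2,\qquad|U_{c'\eps}|\geq c\,\eps^2.
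\end{equation}

\emph{Claim.} If $D^j\in\mathcal D$ and $\eps(D^j)\to0$, then along a subsequence there are $\widetilde D^j\in\mathcal D$ with $\eps(\widetilde D^j)\geq\eps(D^j)$ and $\Psi(\widetilde D^j)/\Psi(D^j)\to0$.

Normalize each $D^j$ as above and suppress $j$. By (\ref{lower}) and Vitali's lemma there are disjoint discs $D_{R_i}(x_i)$ with $x_i\in D_3$ and
\[
c'\eps\leq R_i=R(x_i)\leq C\eps^{2/n},\qquad\sum_iR_i^n\geq c\eps^2.
\]
Each has $\sigma$-measure $\delta_1R_i^n$. By (\ref{mass}) and the Cauchy--Schwarz inequality, $\int_{C_{R_i}(x_i)}s^2\,d\|W\|\geq cR_i^n$. Place a mass $\eps^{-2}R_i^n$ at each $x_i$. Along a subsequence these measures converge to a nonzero measure $\lambda\leq Cq$, where $q$ is as in Lemma \ref{derrick}, applied at twice the scale. By that lemma there are a compact set $Z\subseteq D_3$ and a number $N$ such that
\[
\lambda(Z)>0,\qquad\sigma_\infty(D_r(x))\leq Nr^d\quad\text{for }x\in Z,\ r\leq1.
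\]
By (\ref{outer}) we may also assume $\sigma(D_r(x))\leq N\eps^2r^d$ for $x\in D_3$ and $r\geq1$, and that $N\geq1$. Keep only those $x_i$ within distance $o(1)$ of $Z$, where the distance tends to zero so slowly that still $\sum R_i^n\geq c\eps^2$. Constants may now depend on $N$ and $\lambda(Z)$.

Let $r_i$ be the largest radius with $\sigma(D_{r_i}(x_i))\geq2N\eps^2r_i^d$. It exists and $r_i\geq R_i$, because $R_i^{n-d}\geq c\eps^{3/2}\gg\eps^2$. The choice of $Z$ and $N$ gives $\max r_i\to0$. By maximality, equality holds at $r_i$ and $D_{r_i}(x_i)$ satisfies the growth condition in (\ref{outer}). Moreover
\[
\eps^2\leq\eps(D_{r_i}(x_i))^2=2N\eps^2r_i^{-3/2}\leq C\eps^{1/2}.
\]
So these discs belong to $\mathcal D$.

Select a subfamily for which the discs $D_{4r_i/\theta}(x_i)\subseteq D_4$ are disjoint and their fivefold enlargements cover all the retained $D_{R_i}(x_i)$. Comparing $\sigma$-measures gives $\sum r_i^d\geq c$ over this subfamily. Hence
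\[
\sum r_i^{n-2}\geq c(\max r_i)^{-1/2}\to\infty,\qquad\text{while}\qquad\sum r_i^{n-2}\,\Psi(D_{r_i}(x_i))\leq\alpha(D_4)\leq\Psi(D).
\]
One of the discs $D_{r_i}(x_i)$ is therefore the required $\widetilde D$, and the claim is proved.

Finally let $f(t)=\inf\{\Psi(D):D\in\mathcal D,\ \eps(D)\geq t\}$. By (\ref{lower}), $f(t)>0$ for $t>0$. By the claim, $f(t)\to0$ as $t\to0$. Take $t_j\to0$ and $D^j\in\mathcal D$ with $\eps(D^j)\geq t_j$ and $\Psi(D^j)\leq2f(t_j)$. By (\ref{lower}), $\eps(D^j)\to0$. The claim then gives discs with $\eps(\widetilde D^j)\geq t_j$ and $\Psi(\widetilde D^j)<f(t_j)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
It suffices to show that $V$ has no triple junction in $B_{3/2}$ when $\eps$ is small. Indeed, the singular set there is then $\cH^{n-1}$-null, and $\op{reg}V$ is stable by (\ref{hardy}). The Sheeting Theorem of~\cite[Theorem 3.3]{Wic} says that a stationary integral varifold with stable regular part, no junctions and bounded mass, which is sufficiently close to a hyperplane, is in the interior a sum of ordered minimal graphs whose $C^{1,\beta}$ norms are bounded by a constant times the $L^2$ height. The theorem then follows from Schauder estimates.

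Suppose then that $V_j\in\cS(B_2)$ have mass at most $\Lambda$, satisfy $E\to0$, and have triple junctions in $B_{3/2}$. Define
\[
\mathcal E(X,r)=\min_{|\omega|=1}r^{-n}\int_{B_r(X)}\big(1-(\nu\cdot\omega)^2\big)\,d\|V\|.
\]
Let $\kappa=\kappa(n,\Lambda)>0$ be small. In particular, we require that $\mathcal E(X,r)>\kappa$ at a triple junction $X$ for all small $r$.

\emph{Step 1: an entire limit.} By Caccioppoli's inequality, the supremum $\rho_j$ of the radii $r\leq1/8$ for which $\mathcal E(X,r)\geq\kappa$ for some $X\in B_{7/4}$ tends to zero. Put $L_j=\rho_j^{-1/2}$. Start with a small ball $B_r(X)$ centered at a triple junction. Whenever there is a ball $B_{r'}(X')$ with
\[
|X'-X|\leq L_jr,\qquad2r\leq r'\leq L_jr,\qquad\mathcal E(X',r')\geq\kappa,
\]
move to it. The process ends, and the centers move by at most $2L_j\rho_j\to0$ in total. Rescale the last ball to $B_1$. A subsequence converges to an entire limit $W$, with mass ratios bounded in terms of $n$ and $\Lambda$, such that
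\begin{equation}\label{picked}
\mathcal E(0,2)>0,\qquad\mathcal E(X,r)\leq\kappa\quad\text{for all }X\text{ and all }r\geq2.
\end{equation}
Let $H(R)$ be the least $H$ such that $\op{spt}\|W\|\cap\overline B_R$ lies within distance $H$ of a hyperplane through $0$. Tangent cones to $W$ at infinity satisfy $\mathcal E(0,1)\leq\kappa$. By compactness, $H(R)\leq\kappa'R$ for all large $R$, where $\kappa'\to0$ as $\kappa\to0$. We will prove that $H(R)=O(R^{1/8})$.

\emph{Step 2: the size of $U_\tau$.} Fix a large $R$. Rotate so that an optimal hyperplane for $H(40R)$ is horizontal, and rescale $W$ by $1/R$. The part of the result in $\op{int}D_9\times(-1,1)$ belongs to $\overline\cS_\Lambda$, after increasing $\Lambda$. With $h_0=H(40R)/R$, Caccioppoli's inequality gives $\int_{B_{30}}s\leq Ch_0^2$. We claim that for $\tau=2/R$,
\begin{equation}\label{goodlambda}
|U_\tau|\leq C\kappa h_0^2.
\end{equation}

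Let $R(x)\geq\tau$. By (\ref{mass}), a bounded number of balls of radius $R(x)$ centered on the support cover the support over $D_{R(x)}(x)$. One of them, $B_{R(x)}(X)$, satisfies $\int s\geq cR(x)^n$. Hence, for some constant $c_1>0$,
\begin{equation}\label{steep}
\|W\|\big(B_{R(x)}(X)\cap\{s\geq c_1\}\big)\geq c_1R(x)^n.
\end{equation}
Let $c_2$ be much smaller than $c_1^2$. Let $t\in[R(x),1]$ be the largest radius with $\int_{\overline B_t(X)}s\geq c_2t^n$; it is small because $h_0$ is. The mean of $s$ in $B_{5t}(X)$ is at most $Cc_2$. By (\ref{picked}), the optimal $\omega$ for this ball is then within $C\sqrt{c_2+\kappa}$ of the vertical. Chebyshev's inequality and (\ref{picked}) give
\[
\|W\|\big(B_{5t}(X)\cap\{s\geq c_1\}\big)\leq C\kappa t^n\leq C\kappa\int_{\overline B_t(X)}s.
\]
By Vitali's lemma, the part of $\{s\geq c_1\}$ in the union of all the balls $\overline B_t(X)$ has measure at most $C\kappa h_0^2$. Apply Vitali's lemma again, to the discs $D_{2R(x)}(x)$, and use (\ref{steep}). This proves (\ref{goodlambda}).

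\emph{Step 3: the growth of $H$.} We now have $m(2/R)\leq CR^{-2}+C\kappa h_0^2$. Given $\theta$ and $\theta'$, Lemma \ref{decay}(b) therefore applies with $h=Ch_0+C'/R$, provided $\kappa$ is small and $C'$ and $R$ are large. Optimal hyperplanes at scale $2\theta'R$ are nearly horizontal, so $b(\theta')\leq2H(2\theta'R)/R$. Thus, for all large $R$,
\begin{equation}\label{three}
H(\theta R)\leq C\theta^2H(40R)+CH(2\theta'R)+C'',
\end{equation}
where $C\geq1$ is independent of $\theta$ and $\theta'$, and $C''$ is independent of $R$.

The function $\overline H(R)=\sup_{t\geq1}t^{-3/2}H(tR)$ is finite and also satisfies (\ref{three}). In addition, $\overline H(40R)\leq(40/\theta)^{3/2}\overline H(\theta R)$. Choose $\theta$ so that $C\theta^2(40/\theta)^{3/2}\leq\frac12$. Then choose $\theta'$ so that $2C<(\theta/2\theta')^{1/8}$, and finally choose $\kappa$. We obtain
\[
\overline H(\theta R)\leq2C\,\overline H(2\theta'R)+2C'',
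\]
and iteration gives $H(R)=O(R^{1/8})$.

Optimal hyperplanes at scales $R$ and $2R$ now make an angle $O(R^{-7/8})$. They therefore converge to a hyperplane, which we take to be horizontal, and $|y|\leq K(1+|x|^{1/8})$ on $\op{spt}\|W\|$ for some $K$. Lemma \ref{liouville} gives $\mathcal E(0,2)=0$, contrary to (\ref{picked}).
\end{proof}

\section{Proof of Theorem \ref{thm2}}

Suppose some rescaling of $V$ about $X\in\op{spt}\|V\|$ is sufficiently close to a multiple of a hyperplane. Then Theorem \ref{mainthm} applies to the same rescaling of $V_j$ for large $j$. The graphs converge smoothly, and by the maximum principle their limits are equal or disjoint. So $X\in\op{reg}V$, which proves (i).

It follows that, for some $\eps=\eps(n,\Lambda)$, the set $\op{sing}V\cap B_1$ consists of points about which no rescaling is $\eps$-close to a multiple of a hyperplane. Naber and Valtorta~\cite{NV} proved that, for any stationary integral varifold in $B_2$ with mass at most $\Lambda$, the set of such points in $B_1$ is $(n-1)$-rectifiable with $\cH^{n-1}$ measure at most $C(n,\Lambda,\eps)$. Applying this also in smaller balls proves (ii).

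For (iii), write points as $(w,z)\in\R^2\times\R^{n-1}$ and let $P=\{z=0\}$. Call a nonplanar cone $\mathbf C=\mathbf C_0\times\R^{n-1}$ \emph{attainable} if it is a limit of multiplicity one varifolds $V_j\in\cS(B_2)$ with $\Sigma_j\cap P=\emptyset$ and
\begin{equation}\label{morrey}
\kappa_j=\sup_{X\in P\cap B_1,\ r\leq1}r^{1-n}\int_{B_r(X)}|A|^2\,d\|V_j\|\to0.
\end{equation}

After a rotation, each nonplanar cone in (iii) is attainable. Indeed, it is a limit of rescalings of the $V_j$, for which $\int|A|^2$ is locally bounded by (\ref{hardy}). By the maximal inequality in the variable $z$, there are bounded $z_j$ for which the supremum in (\ref{morrey}), with $\{z=z_j\}$ in place of $P$, stays bounded. By (S1) we can also arrange that this plane misses $\Sigma_j$. Translate by $-z_j$ and dilate by factors tending slowly to infinity.

We show by induction on density that the angles of an attainable cone $\mathbf C$ are multiples of $\pi/3$. Fix a small $\eps$, depending on $\mathbf C$, and put $r_k=2^{-k}/100$. Starting with $X_0=0$, choose $X_k\in P\cap B_{r_{k-1}}(X_{k-1})$, for as long as possible, so that the rescaling of $V_j$ about $X_k$ by $1/r_k$ is $\eps$-close to $\mathbf C$ in $B_8$. Necessarily $|X_{k+1}-X_k|\leq r_k/100$.

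By Theorem \ref{mainthm}, in $B_{6r_k}(X_k)$ and at distance more than $r_k/10$ from the axis, $V_j$ consists of minimal graphs over the half-hyperplanes of $X_k+\mathbf C$. By (\ref{morrey}) and elliptic estimates, the normal of each graph oscillates by at most $C(\kappa_jr_k)^{1/2}$. The graphs at consecutive scales overlap. So their normals converge to those of $\mathbf C$ as $j\to\infty$, uniformly in $k$.

If the process never stops for some $j$, then $\lim X_k\in P$ is a singular point of $V_j$, hence a triple junction. For small $\eps$ the cone $\mathbf C$ then consists of three half-hyperplanes of multiplicity one, and we are done by (\ref{balance}).

Otherwise rescale at the last step and pass to an entire limit $W$. It is not a translate of $\mathbf C$, since then the process could have been continued. By monotonicity its density at infinity is at most the density of $\mathbf C$. By the convergence of the normals, $W$ has a tangent cone at infinity $\mathbf C'$ which agrees with $\mathbf C$ near the unit circle of $P$.

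We next show that $W$ is invariant in the $z$ directions. By (\ref{curl}) and (\ref{morrey}), the rows of $\nu\otimes\nu\,\|W\|$ are curl free. So this measure is $D^2\phi$ for a convex function $\phi$. The function $\phi$ is Lipschitz, since $\Delta\phi(B_R)=\|W\|(B_R)\leq CR^n$. Its blow-down is the support function $h_K$ of the closed convex hull $K$ of the range of $D\phi$, and $D^2h_K=\nu\otimes\nu\,\|\mathbf C'\|$. In the same way $\mathbf C$ corresponds to a polygon $K_0\subset P$. After a translation of $K$, we have $h_K=h_{K_0}$ near the unit circle of $P$. Thus $K$ contains the vertices of $K_0$, and $h_K\geq h_{K_0}$. On the other hand,
\[
\int_{\partial B_1}h_K=\|\mathbf C'\|(B_1)\leq\|\mathbf C\|(B_1)=\int_{\partial B_1}h_{K_0}.
\]
So $K=K_0$. Hence $W=W_0\times\R^{n-1}$, where $W_0$ has tangent cone $\mathbf C_0$ at infinity.

By Theorem \ref{mainthm}, $W_0$ is a locally finite network of straight edges. It is not a cone, so each vertex has density less than that of $\mathbf C_0$. The cone at each vertex is attainable, because (\ref{morrey}) is preserved by further dilation about points of $P$. By induction, the angles at every vertex are multiples of $\pi/3$.

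It remains to see that the network is connected. Each component is stationary, so it has its own convex potential and its complementary regions are convex. If there were more than one component, each would therefore lie in a half-plane. Its tangent cone at infinity would be a line, so the gradient of its potential would lie in a segment, and the component would itself be a line. These lines would be parallel, whereas $\mathbf C$ is nonplanar. Thus the directions of all edges of $W_0$, and hence of all rays of $\mathbf C_0$, differ by multiples of $\pi/3$. This proves (iii). \qed

\end{document}
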